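\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ind}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\gb}{\beta}
\newcommand{\gd}{\delta}
\newcommand{\gep}{\varepsilon}
\newcommand{\go}{\omega}
\newcommand{\M}{\mathrm M}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Fluctuations of directed polymers]{Directed polymers in a random
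environment:\\ divergence of fluctuations in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the directed polymer on $\Z^d$ and its zero temperature limit,
directed last passage percolation, for weights that are Gaussian or have a
Gaussian component. On a tree the fluctuations of the logarithm of the
partition function stay bounded at low temperature, and it is an old question
whether this can happen on $\Z^d$ when $d$ is large. We prove that, for every
$d\ge1$ and in the whole localized phase:
\begin{enumerate}
\item the variance of the logarithm of the partition function, or of the last
passage time, tends to infinity with the length of the polymer;
\item for most lengths and at most times, almost all of the polymer measure
is carried by one region of bounded diameter.
\end{enumerate}
Both results come from the fact that every fractional moment of the partition
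function grows at a faster exponential rate than its typical value would
suggest. This is proved with a finite-volume criterion for fractional moments,
and it is exploited through a rare-stretch strategy.
\\ \\
2020 \textit{Mathematics Subject Classification: 60K35, 60K37, 82B44}
\\ \\
\textit{Keywords: Directed Polymers, Last Passage Percolation, Fluctuation
Lower Bounds, Path Localization, Fractional Moments, Rare Stretches}
\end{abstract}

\maketitle

\section{Introduction}

A directed polymer is a random walk path on $\Z^d$ that collects independent
random rewards, attached to the space-time sites it visits. At high
temperature, and if $d\ge3$, the path ignores the rewards and diffuses. At low
temperature it localizes on favorable sites, and at zero temperature it is the
geodesic of a last passage percolation problem. The logarithm of the partition
function is also the height of a growing interface, and the localized phase is
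the strong coupling phase of the Kardar--Parisi--Zhang equation. We refer to
\cite{Comets} for an introduction.

The first question to ask about this height is whether its fluctuations grow
with time. For $d=1$ they do. If $\Z^d$ is replaced by a tree, which stands for
$d=\infty$, they do not \cite{DS,ABR}. The physical literature disagrees on
what happens in between. Some authors predict an upper critical dimension, at
most equal to four, above which the interface is flat \cite{LK,CM}. Numerical
work points instead to a rough interface in dimension four \cite{MPPR}. On the
mathematical side the divergence of the variance has been established for
planar models, but we know of no proof of it for any $d\ge2$. The same question
for first passage percolation is among the open problems of \cite{ADH}.

Here we show that the variance diverges in every dimension, everywhere in the
localized phase, when the weights have a Gaussian component. The same proof
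shows that the polymer follows a single corridor of bounded width.

Our tools are the two that Bodineau, Giacomin, Lacoin and Toninelli \cite{BGLT}
used to locate the critical curve of a copolymer. The first, which originates
in \cite{DGLT}, is to control a {\sl fractional moment} of the partition
function in one finite volume by H\"older's inequality, and to propagate the
bound to all volumes. The second is a {\sl rare-stretch strategy} in which a
block counts as rich when its own partition function is large, so that the path
is left free to optimize inside the block. We use the first tool to prove that
rich blocks are cheap: a gain $h$ can be had with probability $e^{-o(h)}$. We
use the second to deduce that few paths can compete with the best one, because
otherwise one of them would find a rich block. The best of a few competitors
cannot be sharply concentrated, and this gives the result.

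\begin{rem}
On a tree rich blocks are not cheap, and the number of competitors grows
exponentially with the energy gap that one allows. This is the usual picture
for systems of competing particles with a stationary front \cite{RA}. The
difference comes from the polynomial growth of $\Z^d$, which is used in
Section~\ref{sec:frac}.
\end{rem}

\section{The model and the results}

\subsection{The model}

Fix $d\ge1$ and write $|\cdot|$ for the supremum norm on $\Z^d$. Let $\Omega_n$
be the set of nearest-neighbor paths $S=(S_0,\dots,S_n)$ with $S_0=0$. The
energy of a path is
\begin{equation}
H(S):=\sum_{t=1}^n\go(t,S_t).
\end{equation}

\begin{definition}\label{def:env}
The {\sl environment} $\go=\{\go(t,x)\}_{t\ge1,\,x\in\Z^d}$, of law $\bbP$, is
of the form $\go=g+\zeta$. Here $g$ and $\zeta$ are independent IID fields, $g$
is standard Gaussian, and $\bbE\, e^{s|\zeta(1,0)|}<\infty$ for every $s>0$. We
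set $\M(s):=\bbE\, e^{s\go(1,0)}$.
\end{definition}

The main example is $\zeta=0$. Multiplying $\go$ by a constant amounts to a
change of temperature, so the Gaussian component may be as small as one likes.

We treat positive and zero temperature together. For $\gb\in(0,\infty]$ and a
finite family $a$ of non-negative numbers, let
$\|a\|_\gb=(\sum_i a_i^\gb)^{1/\gb}$, with $\|a\|_\infty=\max_ia_i$. We use the
convention $1/\infty=0$, and we record that
\begin{equation}\label{eq:basic}
\|a\|_\gb^p\le\sum_i a_i^p\qquad\text{for every finite }p\in(0,\gb].
\end{equation}
For $\cA\subset\Omega_n$ we define
\begin{equation}
Z_n(\cA):=\big\|(e^{H(S)})_{S\in\cA}\big\|_\gb,\qquad
Z_n:=Z_n(\Omega_n),\qquad F_n:=\log Z_n .
\end{equation}
For $\gb<\infty$ the usual partition function is $Z_n^\gb$, and the polymer
measure is $\mu_n(\cA):=(Z_n(\cA)/Z_n)^\gb$. For $\gb=\infty$, $F_n$ is the last
passage time, and $\mu_n$ denotes the Dirac mass on the almost surely unique
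maximizer of $H$. We also write $\mu_n(\cdot)$ for averages.

\subsection{The free energy and the phase diagram}

By Jensen's inequality the sequence $\bbE F_n$ is super-additive, and
\begin{equation}
f:=\lim_{n\to\infty}\frac{\bbE F_n}n=\sup_{n}\frac{\bbE F_n}n
\end{equation}
is finite. For $\gb<\infty$ it satisfies the annealed bound
$f\le\gb^{-1}\log(2d\,\M(\gb))$. The {\sl localized phase}, also called the
very strong disorder phase, is
\begin{equation}
\cL:=\big\{\gb\in(0,\infty):\ f<\gb^{-1}\log(2d\,\M(\gb))\big\}\cup\{\infty\}.
\end{equation}
It is known that $\cL=(\gb_c,\infty]$, with $\gb_c=0$ for $d\le2$ and
$0<\gb_c<\infty$ for $d\ge3$. See \cite{Comets,CV,Lacoin}, and \cite{BN} for
sharp high temperature estimates when $d=2$. Junk and Lacoin \cite{JL1,JL2}
proved that $\gb_c$ is also the threshold of weak disorder, so that $F_n-nf$
converges almost surely for $0<\gb<\gb_c$. Our proofs use only the definition
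of $\cL$.

We normalize the partition functions by their typical growth:
\begin{equation}
Y_n:=e^{-nf}Z_n,\qquad Y_n(x):=e^{-nf}Z_n(S_n=x).
\end{equation}
The next fact is standard, and we include a proof for convenience.

\begin{lemma}\label{th:p2p}
As $\ell\to\infty$ along even integers, $\bbE|\log Y_\ell(0)|=o(\ell)$.
\end{lemma}

\begin{proof}
Assume first that $\zeta$ is bounded. For a site $x$ that can be reached in $n$
steps, $F_n(x):=\log Z_n(S_n=x)$ is a $\sqrt n$-Lipschitz function of $g$. It
changes by a bounded amount when $\zeta$ is modified at one time. The Gaussian
concentration and bounded differences inequalities therefore give
$\bbE\max_x|F_n(x)-\bbE F_n(x)|=O(\sqrt{n\log n})$. Since
$F_n\le\max_xF_n(x)+\gb^{-1}d\log(2n+1)$, we get
$\max_x\bbE F_n(x)\ge nf-o(n)$. By concatenation and reflection
$\bbE F_{2n}(0)\ge2\max_x\bbE F_n(x)$, while $F_{2n}(0)\le F_{2n}$. The claim
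follows in this case.

In general, replacing $\zeta$ by $\zeta\ind_{|\zeta|\le u}$ changes $F_n$ and
$F_n(x)$ by at most $\max_S\sum_t(|\zeta|\ind_{|\zeta|>u})(t,S_t)$. For every
$s>0$ this quantity has mean at most
$ns^{-1}\log(2d\,\bbE\exp(s|\zeta|\ind_{|\zeta|>u}))$. We conclude by letting
$u\to\infty$ and then $s\to\infty$.
\end{proof}

\subsection{Fluctuations, localization and a look at the literature}

For $d=1$ the fluctuations of $F_n$ are of order $n^{1/3}$ in exactly solvable
models \cite{Johansson,Sepp}. For general planar models, lower bounds of order
$\sqrt{\log n}$ go back to Newman and Piza \cite{NP} and to Pemantle and Peres
\cite{PP}. For polymers and last passage percolation see \cite{Piza,BCfluct}.
These arguments spread a perturbation over the whole region that the path may
visit. They rely on the divergence of $\sum_t t^{-d}$, and for $d\ge2$ they give
only a constant. Nakajima \cite{Nakajima} proved, for first passage percolation
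in any dimension, that the distance between the mean passage time and its
linear approximation diverges. That distance diverges on a tree as well, so it
does not decide whether the random fluctuations are bounded.

Concerning paths, it is classical that in $\cL$ the law of the endpoint has
atoms \cite{CH,CSY}. Bates and Chatterjee \cite{BCend} showed that it is
asymptotically purely atomic. Their description allows the mass to be shared
among several mutually distant regions, and they ask whether there is only one.
Localization of the whole path has been proved in the sense of a positive
overlap with one path, or with one among finitely many paths
\cite{Chatterjee,BCgauss,Bates}. Localization in a single region of bounded
size, which is what the droplet picture of \cite{FH} suggests, has been proved
for exactly solvable models with $d=1$ \cite{CN,DZ}.

\subsection{New results}

\subsubsection{Fluctuations diverge}

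Our main result is the following.

\begin{theorem}\label{th:fluct}
For every $d\ge1$ and every $\gb\in\cL$, including $\gb=\infty$,
\begin{equation}\label{eq:var}
\lim_{n\to\infty}\bbE|F_n-\bbE F_n|=\infty,
\qquad\text{and hence}\qquad
\lim_{n\to\infty}\operatorname{Var}F_n=\infty .
\end{equation}
Moreover, for every $a>0$,
\begin{equation}\label{eq:anti}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\ \sup_{y\in\R}\,
\bbP\big(F_n\in[y,y+a]\big)=0 .
\end{equation}
In particular, no centering makes the sequence $\{F_n\}_n$ tight.
\end{theorem}

\subsubsection{A single corridor}

The average mass of the most favorable region of radius $r$ is
\begin{equation}
\cC_n(r):=\frac1n\sum_{t=1}^n\ \max_{z\in\Z^d}\,\mu_n\big(|S_t-z|\le r\big).
\end{equation}

\begin{theorem}\label{th:corridor}
For every $d\ge1$ and every finite $\gb\in\cL$,
\begin{equation}
\lim_{r\to\infty}\ \liminf_{N\to\infty}\ \frac1N\sum_{n=1}^N\bbE\,\cC_n(r)=1 .
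\end{equation}
\end{theorem}

\subsubsection{Fractional moments}

Both theorems rest on the next one. For finite $p\in(0,\gb]$ let
\begin{equation}
\Lambda(p):=\lim_{n\to\infty}\frac1n\log\bbE\,Y_n^p .
\end{equation}
The limit exists and is non-negative, by Lemma~\ref{th:criterion} below. If
$\gb<\infty$, then $\gb\in\cL$ means exactly that $\Lambda(\gb)>0$.

\begin{theorem}\label{th:frac}
For every $d\ge1$ and every $\gb\in\cL$, we have $\Lambda(p)>0$ for all finite
$p\in(0,\gb]$.
\end{theorem}

On a tree the corresponding function vanishes on a whole interval to the right
of the origin.

\begin{rem}
Let us state what is not proved here. We obtain no rate of divergence in
\eqref{eq:var}, and the positivity of the fluctuation exponent remains open.
Theorem~\ref{th:corridor} concerns typical intermediate times and not the
endpoint. The Gaussian component of $\go$ is essential in
Section~\ref{sec:resample}, and undirected first passage percolation is not
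covered.
\end{rem}

From now on $\gb\in\cL$ is fixed.

\section{Fractional moments and rich slabs}\label{sec:frac}

In this section we prove Theorem~\ref{th:frac}. We start from the finite-volume
criterion, which for directed polymers is due to Comets and Vargas \cite{CV}.

\begin{lemma}\label{th:criterion}
Let $p\in(0,\gb]$ be finite. Then
$\Lambda(p)=\sup_n n^{-1}\log\bbE Y_n^p\in[0,\infty)$, and
\begin{equation}\label{eq:criterion}
\sum_x\bbE\,Y_n(x)^p\ge1\qquad\text{for every }n .
\end{equation}
\end{lemma}

\begin{proof}
For every $p>0$ we have $Z_n^p\le(2d)^{np/\gb}\sum_Se^{pH(S)}$, so
\begin{equation}\label{eq:crude}
\bbE Y_n^p\le e^{C_pn}
\end{equation}
for some constant $C_p>0$. Let $Y_m^{x}$ be the analog of $Y_m$ for the paths
that start from $x$ at time $n$. For $p\le\gb$, concavity gives
$Y_{n+m}^p\ge Y_n^p\sum_x\mu_n(S_n=x)(Y_m^x)^p$. Hence $\log\bbE Y_n^p$ is
super-additive. Jensen's inequality and $\bbE\log Y_n=o(n)$ give
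$\Lambda(p)\ge0$.

Finally, decompose the paths of length $in$ according to
$S_n,S_{2n},\dots,S_{in}$ and apply \eqref{eq:basic}. This yields
$\bbE Y_{in}^p\le(\sum_x\bbE Y_n(x)^p)^i$. If \eqref{eq:criterion} failed, we
would have $\Lambda(p)<0$.
\end{proof}

A positive value of $\Lambda$ produces rich stretches.

\begin{lemma}\label{th:rich}
Let $q\in(0,\gb]$ be finite and such that $\Lambda(q)>0$. There exist an even
integer $\ell_0$ and $h>0$ such that, for every $j\ge1$,
\begin{equation}\label{eq:rich}
\bbP\big(Y_{j\ell_0}(0)\ge e^{jh}\big)\ge e^{-qjh}.
\end{equation}
\end{lemma}

\begin{proof}
By concatenation it suffices to treat $j=1$. By \eqref{eq:basic}, for large $n$
there is a site $x$ with $\bbE Y_n(x)^q\ge(2n+1)^{-d}e^{n\Lambda(q)/2}$. Going
to $x$ and back, and using reflection symmetry, we get
\begin{equation}\label{eq:goback}
\bbE Y_{2n}(0)^q\ge(2n+1)^{-2d}e^{n\Lambda(q)} .
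\end{equation}
Suppose that $\bbP(Y_{2n}(0)\ge e^h)<e^{-qh}$ for all $h>0$. By
\eqref{eq:crude} with $p=2q$, this probability is also at most $e^{Cn-2qh}$,
where $C=2C_{2q}$. Then
\[
\bbE Y_{2n}(0)^q\le1+q\int_0^\infty\min(1,e^{Cn-qh})\,dh=2+Cn ,
\]
which contradicts \eqref{eq:goback} for large $n$.
\end{proof}

The idea of the proof of Theorem~\ref{th:frac} is as follows. Suppose that $p$
is the largest zero of $\Lambda$. Very rich short stretches are then absent,
with high probability, from a box of polynomial size. Yet they are almost free
of charge when the $p$-th moment is computed, and they can be placed at many
different times. So the environments without such stretches contribute very
little to the $p$-th moment, and this violates \eqref{eq:criterion} for the
exponent $p/2$.

Junk and Lacoin \cite{JL1,JL2} used the presence of such stretches as a test
event for the exponent $p=\gb$, where a size-biased measure with a spine is
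available. There is no spine for $p<\gb$. We replace it by counting insertions,
in the manner of Kesten's pattern theorem \cite{Kesten}.

\begin{proof}[Proof of Theorem~\ref{th:frac}]
Set $\Lambda(0)=0$. As a supremum of continuous convex functions, $\Lambda$ is
convex and lower semicontinuous. Its zero set is therefore a closed interval
starting at $0$. We have $\Lambda(\gb)>0$ if $\gb<\infty$. If $\gb=\infty$, then
$\Lambda(q)\ge\log\M(q)-qf>0$ for large $q$. So the zero set is $[0,p]$ with
$p<\gb$. We assume that $p>0$ and look for a contradiction. By
Lemma~\ref{th:criterion},
\begin{equation}\label{eq:le1}
\bbE Y_n^p\le1\qquad\text{for every }n .
\end{equation}

\smallskip\noindent{\it Step 1: rich slabs.}
Let
\[
c:=\frac{3d+3}p,\qquad k:=4d+4,\qquad q:=\min\Big(\gb,\,p+\frac1{4c}\Big).
\]
Since $q>p$, Lemma~\ref{th:rich} provides $\ell_0$ and $h$. For a large integer
$m$ put
\[
j:=\lceil (c/h)\log m\rceil,\qquad \ell:=j\ell_0,\qquad u:=e^{jh},\qquad
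n:=m\ell .
\]
Then $\ell=O(\log m)$, $m^c\le u\le e^hm^c$ and
$\bbP(Y_\ell(0)\ge u)\ge u^{-q}$.

The $i$-th {\sl slab} is the environment at the times
$(i-1)\ell+1,\dots,i\ell$. Let $Y^{(i)}(x)$ be the analog of $Y_\ell(0)$ for
the paths that go from $x$ at time $(i-1)\ell$ to $x$ at time $i\ell$. It
depends only on the sites of the slab within distance $\ell/2$ of $x$. Call the
slab {\sl rich} if $Y^{(i)}(x)\ge u$ for some $x$ with $|x|\le n$. By
\eqref{eq:le1} and Markov's inequality,
\begin{equation}\label{eq:prich}
\bbP(\text{a given slab is rich})\le(2n+1)^dm^{-3d-3}.
\end{equation}
We take $m$ so large that this is at most $1/2$.

\smallskip\noindent{\it Step 2: inserting one slab.}
We claim that, for every non-negative function $a$ supported on $\{|x|\le n\}$,
\begin{equation}\label{eq:one}
\bbE\Big[\big\|aY^{(i)}\big\|_\gb^p\,;\ \text{slab $i$ is rich}\Big]\ge
\Theta\,\|a\|_\gb^p,\qquad \Theta:=\frac{u^{p-q}}{2(2\ell+1)^d}.
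\end{equation}
For $|x|\le n$, let $E_x$ be the event that $Y^{(i)}(x)\ge u$ and that
$Y^{(i)}(x')<u$ for all $x'$ with $|x'|\le n$ and $|x'-x|>\ell$. These two
conditions are independent, so $\bbP(E_x)\ge u^{-q}/2$. At most $(2\ell+1)^d$ of
the events $E_x$ occur together. On $E_x$ the slab is rich and
$\|aY^{(i)}\|_\gb\ge u\,a(x)$. The left-hand side of \eqref{eq:one} is thus at
least
\[
(2\ell+1)^{-d}u^p\sum_xa(x)^p\,\bbP(E_x),
\]
and the claim follows from \eqref{eq:basic}. Our choice of $q$ ensures that
$\Theta\ge m^{-1/2}$ for large $m$.

\smallskip\noindent{\it Step 3: inserting $k$ slabs.}
Consider the system made of $m+k$ slabs, and a set $I\subset\{1,\dots,m+k\}$ of
cardinality $k$. Deleting the slabs of $I$ leaves an IID environment of length
$n$, with energy $\widehat H$. Let $t_i$ be the time, in this shorter
environment, at which slab $i\in I$ has been cut out. Keeping only the paths
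that occupy the same site at both ends of each slab of $I$, we get
\begin{equation}\label{eq:keep}
Y_{(m+k)\ell}\ge\Big\|\Big(e^{\widehat H(S)-nf}\prod_{i\in I}Y^{(i)}(S_{t_i})
\Big)_{S\in\Omega_n}\Big\|_\gb .
\end{equation}
As a function of one slab $i\in I$, the right-hand side has the form
$\|aY^{(i)}\|_\gb$ with $a$ supported on $\{|x|\le n\}$. Moreover $\|a\|_\gb$ is
the same expression with the factor $i$ omitted. We can therefore apply
\eqref{eq:one} to the slabs of $I$ one after the other. Let $\cN$ be the event
that none of the first $m$ slabs is rich. We obtain
\[
\bbE\big[Y_{(m+k)\ell}^p\,;\ \text{among the $m+k$ slabs, exactly those of $I$
are rich}\big]\ge\Theta^k\,\bbE[Y_n^p;\cN].
\]
The events on the left are disjoint for different sets $I$, and there are at
least $(m/k)^k$ such sets. Summing over $I$ and using \eqref{eq:le1}, we find
\begin{equation}\label{eq:norich}
\bbE[Y_n^p;\cN]\le\Big(\frac{k}{m\Theta}\Big)^k\le k^km^{-2d-2}.
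\end{equation}

\smallskip\noindent{\it Step 4: the moment of order $p/2$.}
By the Cauchy--Schwarz inequality, \eqref{eq:le1}, \eqref{eq:prich} and
\eqref{eq:norich},
\[
\bbE Y_n^{p/2}\le\bbE[Y_n^p;\cN]^{1/2}+\bbP(\cN^c)^{1/2}
\le k^{k/2}m^{-d-1}+\big((2n+1)^dm^{-3d-2}\big)^{1/2}.
\]
Since $n=O(m\log m)$, it follows that
$\sum_x\bbE Y_n(x)^{p/2}\le(2n+1)^d\,\bbE Y_n^{p/2}$ tends to zero as
$m\to\infty$. This contradicts \eqref{eq:criterion}.
\end{proof}

\section{Rare stretches and the number of competing sites}\label{sec:count}

For $0\le t\le n$ let $w_{n,t}(x):=Z_n(S_t=x)/Z_n$, so that
$\|w_{n,t}\|_\gb=1$. For $A>0$ we define the set of {\sl competing sites} at
time $t$, and a softened version of its cardinality:
\begin{equation}
B_{n,t}:=\big\{x:\ w_{n,t}(x)\ge e^{-A}\big\},\qquad
\Phi_{n,t}:=\sum_x\min\big(e^Aw_{n,t}(x),1\big)^\gb .
\end{equation}
For $\gb=\infty$ this means $\Phi_{n,t}=|B_{n,t}|$. In all cases
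\begin{equation}\label{eq:Phi}
|B_{n,t}|\le\Phi_{n,t}\qquad\text{and}\qquad
\frac{Z_n(S_t\notin B_{n,t})}{Z_n}\le e^{-A}\,\Phi_{n,t}^{1/\gb}.
\end{equation}
We are going to show that $\Phi_{n,t}$ is subexponential in $A$, unless
$\bbE F_n$ grows abnormally fast just after $n$. This growth is measured, for
even $\ell$, by
\begin{equation}
\gd_n(\ell):=\frac1\ell\Big(\bbE F_{n+\ell}-\bbE F_n-\ell f
+\bbE|\log Y_\ell(0)|\Big).
\end{equation}
Note that $\gd_n(\ell)\ge0$, because
$\bbE F_{n+\ell}-\bbE F_n\ge\ell f+\bbE\log Y_\ell(0)$.

\begin{proposition}\label{th:count}
For every finite $\gep\in(0,\gb]$ there exist $\kappa>0$ and an even integer
$\ell_0$ with the following property. If $\ell$ is a sufficiently large multiple
of $\ell_0$ and $A=\kappa\ell$, then for all $0\le t\le n$
\begin{equation}
\bbP\big(\Phi_{n,t}>e^{\gep A}\big)\le\frac{2\,\gd_n(\ell)}\kappa .
\end{equation}
\end{proposition}

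\begin{proof}
By Theorem~\ref{th:frac} we may apply Lemma~\ref{th:rich} with $q=\gep/4$. Set
$\kappa:=h/(2\ell_0)$. If $\ell$ is a multiple of $\ell_0$, then
\[
\pi:=\bbP\big(Y_\ell(0)\ge e^{2A}\big)\ge e^{-\gep A/2}.
\]
We take $\ell$ so large that $e^{\gep A/2}\ge8(2\ell+1)^d$.

Cut the environment after time $t$ and insert there an independent slab of
thickness $\ell$. Let $Y(x)$ be the analog of $Y_\ell(0)$ for the paths that
cross the new slab from $x$ to $x$. The value $F'$ of $F_{n+\ell}$ in the new
environment satisfies
\[
F'-F_n-\ell f\ge\Delta:=\log\|w_{n,t}Y\|_\gb .
\]
By Jensen's inequality (trivially if $\gb=\infty$),
$\Delta\ge\sum_x\mu_n(S_t=x)\log Y(x)$. So the negative part of $\Delta$ has mean
at most $\bbE|\log Y_\ell(0)|$. Since $F'$ has the law of $F_{n+\ell}$, we
deduce that
\begin{equation}\label{eq:gain}
A\,\bbP(\Delta\ge A)\le\bbE\max(\Delta,0)\le\ell\,\gd_n(\ell).
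\end{equation}

Now condition on an original environment for which $\Phi_{n,t}>e^{\gep A}$. Let
$v(x)\in[0,1]$ be the terms of the sum that defines $\Phi_{n,t}$, and put
\[
\Sigma:=\sum_xv(x)\,\ind_{\{Y(x)\ge e^{2A}\}} .
\]
The conditional mean of $\Sigma$ is $\pi\Phi_{n,t}\ge8(2\ell+1)^d$. Its
conditional variance is at most $(2\ell+1)^d\pi\Phi_{n,t}$, because $Y(x)$ and
$Y(x')$ are independent when $|x-x'|>\ell$. By Chebyshev's inequality,
$\Sigma\ge1$ with conditional probability at least $1/2$. On that event
$\|w_{n,t}Y\|_\gb\ge e^{A}\Sigma^{1/\gb}\ge e^A$. Hence
$\bbP(\Delta\ge A)\ge\frac12\bbP(\Phi_{n,t}>e^{\gep A})$, and \eqref{eq:gain}
completes the proof.
\end{proof}

The quantity $\gd_n(\ell)$ is small for most $n$. It is also small for every $n$
at which the fluctuations are bounded.

\begin{lemma}\label{th:regular}
As $\ell\to\infty$ along even integers:
\begin{enumerate}
\item $\displaystyle\lim_{N\to\infty}\frac1N\sum_{n=1}^N\gd_n(\ell)$ tends to
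zero;
\item for every $s>0$, $\gd_n(\ell)$ tends to zero uniformly over the integers
$n\ge\ell$ such that $\bbE|F_n-\bbE F_n|\le s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum in (1) telescopes and $\bbE F_n-nf=o(n)$. The limit in $N$ is therefore
$\bbE|\log Y_\ell(0)|/\ell$, and Lemma~\ref{th:p2p} applies.

For (2), fix $\alpha\in(0,1)$ and let $k:=\lfloor\alpha\ell\rfloor$. Write
$F_m^{t,x}$ for the analog of $F_m$ for the paths that start from $x$ at time
$t$. Then
\[
F_{n+\ell}\le F_{\ell+k}+\max_zF_{n-k}^{\ell+k,z},
\]
where $z$ ranges over the sites that can be reached in $\ell+k$ steps.

Let $\Gamma$ be the set of points of $2\lfloor k/(2d)\rfloor\Z^d$ of norm at most
$3\ell$. For large $\ell$ its cardinality is bounded by a constant $c_\alpha$.
Every $z$ as above is within graph distance $k$ of some $y\in\Gamma$. Since $y$
is even and $z$ has the parity of $k$, some path of exactly $k$ steps joins $y$
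at time $\ell$ to $z$ at time $\ell+k$. Consequently
\[
\max_zF_{n-k}^{\ell+k,z}\le\max_{y\in\Gamma}F_n^{\ell,y}+W,
\]
where $W$ is the maximum of minus the energy over all the $k$-step paths that
start from $\Gamma$ at time $\ell$. We have
\[
\bbE W\le\log c_\alpha+k\log(2d\,\M(-1)),\qquad
\bbE\max_{y\in\Gamma}F_n^{\ell,y}\le\bbE F_n+c_\alpha s,
\]
and $\bbE F_{\ell+k}\le(\ell+k)f$. Altogether
\[
\bbE F_{n+\ell}-\bbE F_n-\ell f\le C\alpha\ell+c_\alpha(s+1),
\]
with $C$ independent of $\alpha$, $\ell$ and $n$. Divide by $\ell$, use
Lemma~\ref{th:p2p}, and let $\ell\to\infty$ and then $\alpha\to0$.
\end{proof}

\section{Box averages and anti-concentration}\label{sec:resample}

In this section we prove Theorems~\ref{th:fluct} and~\ref{th:corridor}. We show
that, in a suitable window of time, the relevant paths run in a small number of
narrow and well separated tubes. The averages of $g$ over boxes that are wider
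than the tubes then give each tube an independent Gaussian reward of large
variance.

\subsection{Independent competitors}

The following lemma is a variant of the anti-con\-cen\-tra\-tion inequalities for
Gaussian maxima of \cite{Nazarov,CCK}.

\begin{lemma}\label{th:gauss}
Let $X_1,\dots,X_\nu$ be independent standard Gaussian variables, and let
$\varphi_1,\dots,\varphi_\nu$ be Lipschitz functions with
$\varphi_b'\ge\sigma>0$ almost everywhere. Set
\[
G:=\log\big\|(e^{\varphi_b(X_b)})_{b}\big\|_\gb,\qquad
\lambda:=\sqrt{2\log(\nu+1)} .
\]
For every interval $J$ of length $a$,
\begin{equation}\label{eq:gauss1}
\bbP(G\in J)\le\Big(a+\frac1\gb\Big)\frac\lambda\sigma .
\end{equation}
If $\gb<\infty$, the weights $m_b:=e^{\gb(\varphi_b(X_b)-G)}$ satisfy
\begin{equation}\label{eq:gauss2}
\bbE\Big[1-\sum_bm_b^2\Big]\le\frac{\lambda}{\gb\sigma}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gb<\infty$. We have $\sum_bm_b=1$, $\partial_bG=\varphi_b'm_b$ and
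$\partial_bm_b=\gb\varphi_b'm_b(1-m_b)$. Recall also that
$\bbE\max(0,X_1,\dots,X_\nu)\le\lambda$. Gaussian integration by parts gives
\[
\lambda\ge\sum_b\bbE[X_bm_b]\ge\gb\sigma\sum_b\bbE[m_b(1-m_b)],
\]
which is \eqref{eq:gauss2}. Next, let $\psi(y)\in[0,a]$ be the length of
$J\cap(-\infty,y]$. In the same way
\[
a\lambda\ge\sum_b\bbE[X_bm_b\psi(G)]\ge
\sigma\,\bbE\Big[\ind_{\{G\in J\}}\sum_bm_b^2\Big].
\]
Together with \eqref{eq:gauss2}, this proves \eqref{eq:gauss1}. The values of $G$
for a finite $\gb$ and for $\gb=\infty$ differ by at most $\gb^{-1}\log\nu$, so
the case $\gb=\infty$ follows by taking a limit.
\end{proof}

\subsection{The main estimate}

Below, $C$ denotes a constant that depends only on $d$ and $\gb$ and may change
from line to line.

\begin{proposition}\label{th:main}
For every $\eta\in(0,1)$ there exist $\theta>0$ and an infinite set $\mathbb L$
of even integers with the following property. For every $\ell\in\mathbb L$ there
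are $n_*$ and $r_*$ such that, whenever $n\ge n_*$ and $\gd_n(\ell)\le\theta$,
\begin{equation}\label{eq:main1}
\sup_y\bbP\big(F_n\in[y,y+a]\big)\le C(1+a)\eta\qquad\text{for all }a>0,
\end{equation}
and, if $\gb<\infty$,
\begin{equation}\label{eq:main2}
\bbE\,\cC_n(r_*)\ge1-C\eta .
\end{equation}
\end{proposition}

\begin{proof}
Let $\gep:=\min(\eta^3,\gb/2)$. Take $\kappa$ and $\ell_0$ from
Proposition~\ref{th:count}, and set $\theta:=\kappa\eta/2$. Let $\mathbb L$
consist of the multiples $\ell$ of $\ell_0$ that are large enough for that
proposition and satisfy $A:=\kappa\ell\ge1/\gep$. Fix $\ell\in\mathbb L$ and put
\[
V:=e^{\gep A},\qquad K:=\lceil\eta A\rceil\le2\eta A .
\]
If $\gd_n(\ell)\le\theta$, then $\bbP(\Phi_{n,t}>V)\le\eta$ for every $t\le n$.

\smallskip\noindent{\it Step 1: choice of the scale.}
Define $r_1:=1$ and, recursively,
\[
\rho_j:=r_j+1,\qquad L_j:=K\rho_j^d,\qquad r_{j+1}:=2L_j+4r_j .
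\]
Let $j_*:=\lceil V^2/\eta\rceil$, $r_*:=r_{j_*}$ and
$n_*:=\lceil2L_{j_*}/\eta\rceil$. From now on $n\ge n_*$ and
$\gd_n(\ell)\le\theta$.

Say that time $t$ is {\sl $j$-good} if $\Phi_{n,t}\le V$ and no two points of
$B_{n,t}$ are at a distance in $(r_j,r_{j+1}]$. When $\Phi_{n,t}\le V$, the set
$B_{n,t}$ has at most $V$ points, so the second condition fails for at most
$V^2$ values of $j$. Hence
\[
\sum_{j\le j_*}\bbP(t\text{ is not $j$-good})\le j_*\eta+V^2\le2j_*\eta .
\]
We can therefore fix $j\le j_*$ such that
\begin{equation}\label{eq:good}
\frac1{n+1}\sum_{t=0}^n\bbP(t\text{ is not $j$-good})\le2\eta .
\end{equation}
We write $r$, $\rho$, $L$ and $R$ for $r_j$, $\rho_j$, $L_j$ and $r_{j+1}$, and
we drop the index $j$ from ``good''.

\smallskip\noindent{\it Step 2: resampling the box averages.}
Let $t_0\in\{0,\dots,n-L\}$ and $I:=\{t_0+1,\dots,t_0+L\}$. We write
$\overline{\bbE}$ for the expectation followed by the uniform average over
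$t_0$. Since $n\ge2L$, each value of $t_0$ has weight at most $2/(n+1)$.

Partition $\Z^d$ into boxes of $\rho^d$ sites, which are cubes of diameter $r$.
For $t\in I$ and a box $Q$, let $\xi_{t,Q}$ be the average of $g(t,\cdot)$ over
$Q$. Put $\xi(t,x):=\xi_{t,Q}$ for $t\in I$ and $x\in Q$, and $\xi(t,x):=0$ for
$t\notin I$. The $\xi_{t,Q}$ are independent centered Gaussian variables of
variance $\rho^{-d}$, and they are independent of $\go-\xi$. With $\tilde\xi$ an
independent copy of $\xi$, let
\[
\tilde\go:=\go-\xi+\tilde\xi,\qquad \cG:=\sigma(\go-\xi,\tilde\xi).
\]
Then $\tilde\go$ has the law of $\go$ and is $\cG$-measurable, while $\xi$ is
independent of $\cG$. Quantities computed in $\tilde\go$ carry a tilde.
{\sl From now on, good times and the sets $B_t:=\tilde B_{n,t}$ refer to
$\tilde\go$}, whereas $\mu:=\mu_n$ refers to $\go$.

We compare the two environments by means of
\[
D:=\tilde F_n-F_n+\mu(H-\tilde H).
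\]
If $\gb<\infty$, then $\gb D$ is the relative entropy of $\mu$ with respect to
$\tilde\mu_n$. If $\gb=\infty$, then $D=\tilde F_n-\tilde H(S^*)$, where $S^*$
maximizes $H$. In both cases $D\ge0$ and, for non-empty $\cA\subset\Omega_n$,
\begin{equation}\label{eq:entropy}
\mu(\cA)\,\log\frac{\tilde Z_n}{\tilde Z_n(\cA)}\le D+\frac{\log2}\gb .
\end{equation}
This is the usual entropy inequality when $\gb<\infty$, and it is immediate when
$\gb=\infty$.

Since $\tilde F_n$ and $F_n$ have the same law, and $\tilde\xi$ is centered and
independent of $\go$, we have $\bbE D=\sum_{t\in I}\bbE\,\mu(\xi(t,S_t))$. For
$\gb<\infty$ and $t\in I$, Gaussian integration by parts gives
\begin{align*}
\bbE\,\mu(\xi(t,S_t))
&=\gb\rho^{-d}\sum_Q\bbE\big[\mu(S_t\in Q)\,\mu(S_t\notin Q)\big]\\
&\le\gb\rho^{-d}\sum_x\bbE\big[\mu(S_t=x)\,\mu(S_t\ne x)\big]
=\rho^{-d}\,\bbE\,\mu(g(t,S_t)).
\end{align*}
The last identity also shows that $\bbE\,\mu(g(t,S_t))\ge0$ for all
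$1\le t\le n$. Both inequalities extend to $\gb=\infty$ by dominated
convergence. Furthermore
\[
\sum_{t=1}^n\bbE\,\mu(g(t,S_t))\le\bbE\max_{S\in\Omega_n}\sum_{t=1}^ng(t,S_t)
\le n\sqrt{2\log(2d)} .
\]
Averaging over $t_0$ and recalling that $L\rho^{-d}=K$, we obtain
\begin{equation}\label{eq:D}
\overline{\bbE}\,D\le2K\sqrt{2\log(2d)}\le C\eta A .
\end{equation}

Say that a path {\sl fails} at time $t$ if $t$ is not good or if
$S_t\notin B_t$. At a good time, \eqref{eq:Phi} and $\gep\le\gb/2$ give
$\tilde Z_n(S_t\notin B_t)\le e^{-A/2}\tilde Z_n$. Therefore, by
\eqref{eq:entropy},
\[
\mu(S\text{ fails at }t)\le\ind_{\{t\text{ is not good}\}}
+\frac2A\Big(D+\frac{\log2}\gb\Big).
\]
Let $\cP$ be the set of paths that do not fail at $t_0$ and that fail at no more
than $L/2$ times of $I$. This set is $\cG$-measurable, and
\[
\mu(\cP^c)\le\mu(S\text{ fails at }t_0)
+\frac2L\sum_{t\in I}\mu(S\text{ fails at }t).
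\]
From \eqref{eq:good}, \eqref{eq:D} and $1/A\le\eta$ we conclude that
\begin{equation}\label{eq:P}
\overline{\bbE}\,\mu(\cP^c)\le C\eta .
\end{equation}

\smallskip\noindent{\it Step 3: the tubes.}
We condition on $\cG$ and assume that $\cP\ne\emptyset$, so that $t_0$ is good.
As $R\ge2r$, being within distance $r$ is an equivalence relation on $B_{t_0}$,
and distinct classes are at distance larger than $R$. Split $\cP$ according to
the class of $S_{t_0}$. This gives non-empty sets $\cP_1,\dots,\cP_\nu$, with
$\nu\le V$. Choose a point $z_b$ in the class that corresponds to $\cP_b$.
During the window $I$, the paths of $\cP_b$ stay in
\[
T_b:=\{x:\ |x-z_b|\le r+L\}.
\]
Let $U_b$ be the set of pairs $(t,Q)$ such that $t\in I$ is good and $Q$ meets
$B_t\cap T_b$. These sets have three properties.
\begin{enumerate}
\item[(i)] Every path of $\cP_b$ visits $U_b$ at least $L/2$ times. Indeed it
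does so at each time of $I$ at which it does not fail.
\item[(ii)] $|U_b|\le2^dL$. Indeed $T_b$ has diameter at most $R$, so at a good
time $B_t\cap T_b$ has diameter at most $r$ and meets at most $2^d$ boxes.
\item[(iii)] For $b\ne b'$, the sets $U_b$ and $U_{b'}$ are disjoint and no path
of $\cP_{b'}$ visits $U_b$. Indeed the boxes of $U_b$ lie within distance $2r+L$
of $z_b$, while $|z_b-z_{b'}|>R=2(2r+L)$.
\end{enumerate}
Define
\[
X_b:=\frac{\rho^{d/2}}{|U_b|^{1/2}}\sum_{(t,Q)\in U_b}\xi_{t,Q},\qquad
\xi^\perp:=\xi-\sum_{b}\frac{X_b}{\rho^{d/2}|U_b|^{1/2}}\,\ind_{U_b}.
\]
Given $\cG$, the $X_b$ are independent standard Gaussian variables, and they are
independent of $\xi^\perp$. We now condition on $\xi^\perp$ as well. By (iii),
$\log Z_n(\cP_b)=\varphi_b(X_b)$ is a function of $X_b$ alone. By (i) and (ii),
the energy of each path of $\cP_b$ is an affine function of $X_b$ with slope at
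least
\[
\frac{L/2}{\rho^{d/2}(2^dL)^{1/2}}=\sqrt{\frac K{2^{d+2}}}=:\sigma .
\]
So $\varphi_b$ is Lipschitz and $\varphi_b'\ge\sigma$. Lemma~\ref{th:gauss}
applies, with $G=\log Z_n(\cP)$ and, for $\gb<\infty$, with
$m_b=\mu(\cP_b)/\mu(\cP)$. Since $\log(\nu+1)\le\gep A+1\le2\gep A$ and
$K\ge\eta A$,
\begin{equation}\label{eq:ratio}
\frac{\lambda^2}{\sigma^2}\le2^{d+4}\,\frac\gep\eta\le2^{d+4}\eta^2 .
\end{equation}

\smallskip\noindent{\it Step 4: conclusion.}
If $\mu(\cP)\ge1/2$, then $0\le F_n-\log Z_n(\cP)\le\gb^{-1}\log2$. Markov's
inequality, \eqref{eq:gauss1} and \eqref{eq:ratio} therefore give
\[
\bbP\big(F_n\in[y,y+a]\big)\le2\,\bbE\,\mu(\cP^c)+C\Big(a+\frac2\gb\Big)\eta .
\]
The left-hand side does not depend on $t_0$. Averaging over $t_0$ and using
\eqref{eq:P} proves \eqref{eq:main1}.

Let now $\gb<\infty$. When $\cP\ne\emptyset$,
\[
\max_z\mu\big(|S_{t_0}-z|\le r\big)\ge\mu(\cP)\max_bm_b
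\ge1-\mu(\cP^c)-\Big(1-\sum_bm_b^2\Big).
\]
When $\cP=\emptyset$ we use the trivial lower bound $1-\mu(\cP^c)=0$. By
\eqref{eq:P}, \eqref{eq:gauss2} and \eqref{eq:ratio},
\[
\overline{\bbE}\,\max_z\mu\big(|S_{t_0}-z|\le r\big)\ge1-C\eta .
\]
Since $r\le r_*$ and $L\le\eta n$, this implies \eqref{eq:main2}.
\end{proof}

\subsection{Proof of Theorems~\ref{th:fluct} and~\ref{th:corridor}}

Fix $\eta\in(0,1)$ and take $\theta$ and $\mathbb L$ from
Proposition~\ref{th:main}. It is important that $\theta$ does not depend on
$\ell$. By Lemma~\ref{th:regular}(1) and Markov's inequality, we can choose
$\ell\in\mathbb L$ such that the set $\{n:\gd_n(\ell)>\theta\}$ has upper density
at most $\eta$. Proposition~\ref{th:main} then gives
\[
\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\sup_y\bbP\big(F_n\in[y,y+a]\big)
\le C(1+a)\eta
\]
and, for $\gb<\infty$,
\[
\liminf_{N\to\infty}\frac1N\sum_{n=1}^N\bbE\,\cC_n(r_*)\ge1-C\eta .
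\]
As $\eta$ is arbitrary and $\cC_n(\cdot)$ is non-decreasing, this proves
\eqref{eq:anti} and Theorem~\ref{th:corridor}.

To prove \eqref{eq:var}, suppose that for some $s>0$ we have
$\bbE|F_n-\bbE F_n|\le s$ for infinitely many $n$. For these $n$,
\begin{equation}\label{eq:half}
\bbP\big(|F_n-\bbE F_n|\le2s\big)\ge\frac12 .
\end{equation}
Choose $\eta$ such that $C(1+4s)\eta<1/2$, with $C$ as in \eqref{eq:main1}. By
Lemma~\ref{th:regular}(2), there is $\ell\in\mathbb L$ such that
$\gd_n(\ell)\le\theta$ for all those $n$ that exceed $\ell$. For large $n$,
\eqref{eq:main1} with $a=4s$ then contradicts \eqref{eq:half}. \qed

\begin{rem}
Formula \eqref{eq:anti} and Theorem~\ref{th:corridor} hold also for the polymer
constrained to $S_n=0$, with averages taken over even $n$. Indeed the slab
inserted in Proposition~\ref{th:count} is crossed with zero displacement, so the
constraint is preserved. Lemma~\ref{th:regular}(1) remains valid by
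Lemma~\ref{th:p2p}, and the proof of Proposition~\ref{th:main} is unchanged. Only
Lemma~\ref{th:regular}(2), which gives \eqref{eq:var} along the full sequence,
uses the free endpoint.
\end{rem}

\end{document}
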